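\documentclass[11pt]{article}
\usepackage[a4paper, margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{subclaim}[theorem]{Subclaim}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Out}{\mathrm{Out}}

\begin{document}

\title{Bellman-Ford in Parallel: A Linear Work--Depth Trade-off for Real Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $1\le t\le n$, we compute single-source shortest paths in a directed graph with arbitrary real edge weights in depth $n^{1+o(1)}/t$ and work $\min\{mt,\,m+nt^2\}\cdot n^{o(1)}$. In particular, the $n^{2+o(1)}$ work bound of Li, Li, and Zhang (2026) can be attained in depth $n^{1/2+o(1)}$, and work $m^{1+\varepsilon}$ suffices for polynomially sublinear depth on every graph. Both statements are new even for non-negative real weights.
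\end{abstract}

\section{Introduction}

Let $G$ be a directed graph with $n$ vertices, $m\ge n$ edges, and real edge weights of either sign. The sequential complexity of single-source shortest paths in $G$ is now known up to subpolynomial factors. Fineman~\cite{Fin24} was the first to beat the $O(mn)$ bound of Bellman-Ford. The shortcutting method of Li, Li, Rao, and Zhang~\cite{LLRZ} then led to time $n^{2+o(1)}$, obtained by Li, Li, and Zhang~\cite{LLZ} and independently by Khanna and Song~\cite{KS26}, and finally to time $m^{1+o(1)}$, obtained by Hair, Li, Li, and Zhang~\cite{HLLZ}. All of these algorithms are assembled from runs of Dijkstra's algorithm.

In the parallel setting, a large gap between integer and real weights remains. For integer weights of magnitude at most $W$, almost-linear work and depth $n^{1/2+o(1)}$ are known up to factors polylogarithmic in $W$, both for non-negative weights~\cite{CF23,RHMGZ} and for negative ones~\cite{ABC}. Much earlier, Spencer~\cite{Spe97} obtained work\footnote{We use $\tilde O(\cdot)$ to hide powers of $\log n$.} $\tilde O(m+nt^2)$ and depth $\tilde O(n/t)$ for non-negative integer weights, again with a dependence on $\log W$. None of these results gives a bound for real weights.

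For non-negative real weights, Dijkstra's algorithm can be run in $\tilde O(m)$ work and $O(n)$ depth~\cite{BTZ}. Depth $\tilde O(d)$ is possible with work $\tilde O(mn+(n/d)^3)$, even for all pairs~\cite{KS21}. The result closest to ours is due to Karczmarz, Nadara, and Soko\l{}owski~\cite{KNS}, who achieve work $\tilde O(m+n^{2-\varepsilon})$ and depth $\tilde O(n^{1-\varepsilon})$ for a small constant $\varepsilon>0$ when the weights are non-negative. To our knowledge, no algorithm of polynomially sublinear depth came close to linear work on sparse graphs. We show that work can be exchanged for depth at a linear rate over the entire range, and that negative weights cost almost nothing extra.

\begin{theorem}\label{thm:main}
For every integer $1\le t\le n$, there is a randomized parallel algorithm that, given a real-weighted directed graph and a source, with high probability returns a shortest path tree or a negative cycle. It has work $\min\{mt,\,m+nt^2\}\cdot n^{o(1)}$ and depth $n^{1+o(1)}/t$, and it only adds, subtracts, and compares weights.
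\end{theorem}

Three consequences are worth stating.
\begin{itemize}
\item With $t=\lceil\sqrt{m/n}\rceil$, the work is $m^{1+o(1)}$ and the depth is $n^{3/2+o(1)}/\sqrt m$. The sequential bound of~\cite{HLLZ} is thus attained in polynomially sublinear depth whenever $m\ge n^{1+\Omega(1)}$.
\item With $t=\lceil\sqrt n\rceil$, the work is $n^{2+o(1)}$, as in~\cite{LLZ,KS26}, and the depth is $n^{1/2+o(1)}$.
\item With $t=\lceil n^{\varepsilon}\rceil$, the work is at most $mn^{\varepsilon+o(1)}$ and the depth is $n^{1-\varepsilon+o(1)}$. On sparse graphs the work overhead is $t$, where Spencer's trade-off has $t^2$ even without weights.
\end{itemize}
We do not obtain almost-linear work together with polynomially sublinear depth when $m=n^{1+o(1)}$. That case remains open for real weights.

\section{Preliminaries}

We work in the CREW PRAM model, where a cell can hold a real number. \emph{Work} is the total number of operations and \emph{depth} is the parallel time. We freely use sorting, prefix sums, pointer jumping, heavy-path decompositions, and batched operations on balanced search trees. All of these take polylogarithmic depth and polylogarithmic work per item. Every factor $n^{o(1)}$ in our bounds is $2^{O(\sqrt{\log n}\log\log n)}$. \emph{With high probability} means with probability $1-n^{-c}$ for any desired constant $c$. The letter $C$ denotes a sufficiently large constant, and $n$ is assumed to exceed a sufficiently large constant.

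Input graphs have no parallel edges. We write $w(u,v)$ for edge weights, $d(u,v)$ for distances, and $P[x,y]$ for the part of a path $P$ between $x$ and $y$. A \emph{feasible potential} is a function $\phi$ with $w(u,v)+\phi(u)-\phi(v)\ge0$ on every edge. Given one, a shortest path computation becomes an instance with non-negative weights.

Besides the usual Chernoff bounds, we use their adaptive form: if $Y_1,\ldots,Y_k\in[0,B]$ and each $Y_i$ has conditional expectation at least $\mu$ given the past, then $\Pr[\sum_i Y_i<k\mu/2]\le\exp(-k\mu/(8B))$.

\section{Technical Overview}

Theorem~\ref{thm:main} is the composition of two independent results.

\begin{theorem}\label{thm:nonneg}
Theorem~\ref{thm:main} holds for graphs with non-negative weights.
\end{theorem}

\begin{theorem}\label{thm:reduction}
With high probability, a shortest path tree or a negative cycle in a real-weighted directed graph can be found using $n^{o(1)}$ computations of shortest path trees in non-negatively weighted graphs with $n^{1+o(1)}$ vertices and $mn^{o(1)}$ edges. Outside these calls, the algorithm has work $mn^{o(1)}$ and depth $n^{o(1)}$, and it only adds, subtracts, and compares weights.
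\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Answer each call in Theorem~\ref{thm:reduction} by Theorem~\ref{thm:nonneg} with the same $t$, after padding the graph to at least $n$ vertices.
\end{proof}

\paragraph{Non-negative weights.} Following Spencer~\cite{Spe97}, we run Dijkstra's algorithm in phases that settle $t$ vertices each. To cross a long path within one phase, every vertex stores a \emph{ball} of about $t$ nearby unsettled vertices. A ball must be rebuilt once half of its members are settled. The danger is that a few vertices lie in almost all balls, in which case every phase destroys almost everything. We therefore cap the number of balls that may depend on one vertex. Setting congested vertices aside in this way is an idea used in~\cite{KNS} and, for dynamic shortest paths, in~\cite{PW20}. Three further ingredients give the linear trade-off.

First, a ball that runs into a congested vertex hands the path over to a ball of the next \emph{generation}, which is rooted at that vertex and has its own congestion counters. Generations shrink geometrically, so a path is handed over only $O(\log n)$ times. Later generations are cleared more often, which keeps them small as congestion accumulates.

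Second, the balls must be built in low depth. We arrange them in $O(\sqrt{\log n})$ \emph{tiers}. Each tier is built from the one below and covers paths that are longer by a factor of about $2^{\sqrt{\log n}}$. The caps grow by only a logarithmic factor per tier, and only $n^{1+o(1)}$ balls are ever built.

Third, building one ball means merging about $t$ balls of size about $t$. We merge them in random order and prune dominated branches, as in the construction of least-element lists~\cite{Coh97,BGSS}. This inspects $\tilde O(t)$ entries and their children instead of $t^2$ entries.

\paragraph{Negative weights.} Here we adapt the shortcutting method of~\cite{LLRZ}, using the shifted vertex copies and strong betweenness of~\cite{LLZ} and the subset betweenness reduction of~\cite{HLLZ}. The sequential consequence of Theorem~\ref{thm:reduction} is the main theorem of~\cite{HLLZ}. Their algorithm, however, interleaves pairs of Dijkstra searches, whereas we need all sequential behavior to be confined to a black box. We obtain this from a particularly simple auxiliary graph. Each vertex has a few copies at real \emph{levels}, and the weight of each edge between copies is rounded up just enough to make the levels a feasible potential. Shortcutting then amounts to choosing new levels.

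\section{Non-Negative Weights}\label{sec:nonneg}

This section proves Theorem~\ref{thm:nonneg}. Let $s$ be the source.

\subsection{Preprocessing and Invariants}

We first make every vertex reachable by adding edges from $s$ that are heavier than any simple path. Next, we replace each vertex by a directed path of zero-weight edges. Its in-edges are spread over an initial part of this path and its out-edges over the rest, with at most $\lceil m/n\rceil$ per new vertex. This increases $n$ and $m$ by constant factors, and all in- and out-degrees are now at most some $\Delta=O(m/n)$.

Finally, we replace each weight $w(e)$ by the pair $(w(e),r_e)$, where $r_e$ is uniform in $\{1,\ldots,n^C\}$, and compare pairs lexicographically. All weights are now positive. By the isolation lemma~\cite{MVV}, with high probability the shortest path from any vertex to any set of at most two vertices is unique. We condition on this event. Thus shortest paths are unique and the distances $d(s,v)$ are distinct. Throughout the section, distances and shortest paths refer to the whole graph.

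The algorithm runs in $\lceil n/t\rceil$ \emph{phases}. Let $U$ be the set of unsettled vertices, initially $V$. Each phase settles the $t$ vertices of $U$ closest to $s$, or all of $U$ if fewer remain. We use the parameters
\[
R=2^{\lceil\sqrt{\log n}\rceil},\qquad L=\max\{1,\lceil\log_R t\rceil\},\qquad J=2\lceil\log n\rceil+1,\qquad \tau_i=4^{L-i+1}t .
\]

\begin{definition}
A \emph{ball} $\beta$ of tier $i\in\{1,\ldots,L\}$ consists of a root $u$, an out-tree of $G$ rooted at $u$ with at most $\tau_i$ vertices, and a radius $\rho(\beta)$, which may be infinite. If the radius is finite, the ball also has exactly $\tau_i$ \emph{witnesses}, which are vertices $x$ with $d(u,x)\le\rho(\beta)$. The ball is \emph{fresh} if its radius is infinite or at least $\tau_i/2$ of its witnesses are in $U$.
\end{definition}

Witnesses need not belong to the tree. For each tier $i$ we maintain sets $X_{i,0},\ldots,X_{i,J}\subseteq U$, and for each \emph{generation} $g\in\{0,\ldots,J-1\}$ a family $\B_{i,g}$ of balls of tier $i$. Whenever tier $i$ is used, it satisfies the following invariants.
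\begin{enumerate}
\item[(I1)] We have $X_{i,0}=U$ and $X_{i,J}=\emptyset$. The family $\B_{i,g}$ consists of one fresh ball rooted at each vertex of $X_{i,g}$.
\item[(I2)] Let $\beta\in\B_{i,g}$, and let $P$ be a shortest path that starts at the root of $\beta$, lies in $U$, has at most $R^i$ edges, and has weight less than $\rho(\beta)$. Then either $P$ is a path in the tree of $\beta$, or $P$ has a vertex $x\in X_{i,g+1}$ such that the (possibly empty) part of $P$ strictly before $x$ is a path in that tree.
\end{enumerate}
By convention, tier $0$ has no balls and all sets $X_{0,g}$ are empty.

\subsection{Truncated Searches}

One procedure serves both to build balls and to settle vertices. A \emph{search} has an origin $o$, an allowed set $A\subseteq U$, a capacity $\tau$, and a tier $j$ whose trees have at most $4\tau$ vertices. It keeps labels on at most $\tau$ vertices of $A$. Each label is the weight of a walk from $o$, and the previous vertex of that walk is stored as the parent.

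Labels change through \emph{offers}. After a batch of offers, each vertex keeps the smallest value it has, and then all but $\tau$ smallest labels are dropped. The \emph{threshold} $\theta$ is the largest label if there are $\tau$ labels, and $\infty$ otherwise. It never increases, and we write $\theta^*$ for its value at the end of the search. A vertex $x$ is \emph{exact} if it holds the label $d(o,x)$ and $d(o,x)<\theta^*$. An exact vertex is never dropped, and its parent is its predecessor on the shortest path from $o$.

A \emph{round} of the search performs the following two steps for $g=0,\ldots,J-1$ in turn.
\begin{itemize}
\item \textbf{Ball step.} Call the labeled vertices of $X_{j,g}$ \emph{hubs}, and call their current labels \emph{offsets}. An \emph{entry} is a pair $(c,x)$, where $c$ is a hub and $x$ is a vertex in the tree of the ball of $c$ in $\B_{j,g}$. Its \emph{value} is the offset of $c$ plus the weight of the tree path from $c$ to $x$. For a set of entries chosen as in Lemma~\ref{lem:ballstep}, offer the value of $(c,x)$ to $x$.
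\item \textbf{Edge step.} For each labeled vertex $c$ and each of its $\tau$ lightest edges $(c,x)$ with $x\in A$, offer the label of $c$ plus $w(c,x)$ to $x$.
\end{itemize}

\begin{lemma}\label{lem:ballstep}
With high probability, a ball step can be performed in $\tilde O(\tau\min\{\Delta,\tau\})$ work and polylogarithmic depth, with the following guarantee. Let $P$ be the shortest path from $o$ to a vertex $x$ with $d(o,x)<\theta^*$, and let $c$ be the last vertex of $P$ that is an exact hub when the step begins. If $P[c,x]$ lies in $A$ and is a path in the tree of $c$, then $x$ is exact after the step.
\end{lemma}

\begin{proof}
Rank the entries at a vertex by increasing value, breaking ties in favor of the larger offset and then by the name of the hub. A label that was present before the step loses all ties. An entry $(c,x)$ \emph{passes} if $x\in A$, its value is less than $\theta$, and it ranks strictly ahead of the current label of $x$, if there is one. It is \emph{live} if it and all its ancestors in the tree of $c$ pass. Since a dropped label is at least $\theta$, an entry that fails once fails for the rest of the step.

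To \emph{explore} a hub is to list its live entries. Every tree is stored with a heavy-path decomposition. We find the longest passing prefix of the top heavy path by testing prefixes of length $1,2,4,\ldots$, and then recurse in parallel on the light children of that prefix. For a hub with $k$ live entries, this takes polylogarithmic depth and $\tilde O(\min\{(k+1)\Delta,\tau\})$ work.

Let $z\le\tau$ be the number of hubs. For $\sigma=1,2,4,\ldots$ with $\sigma\le z$, draw $\sigma$ hubs independently and uniformly, explore them in parallel, and then offer all live entries found. Finish with one such iteration in which every hub is explored.

For the guarantee, let $x'$ be a vertex of $P[c,x]$. Any entry at $x'$ of value at most $d(o,x')$ describes the unique shortest path to $x'$, so its hub is an exact hub on $P$. If this hub is not $c$, then it precedes $c$ and has a smaller offset. Hence $(c,x')$ ranks first at $x'$, and its value is less than $\theta^*\le\theta$. All these entries are therefore live when $c$ is first explored, and $x$ becomes exact. The work bound rests on the following subclaim.

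\begin{subclaim}\label{cl:live}
Let $K=\lceil C(z/\sigma)\log n\rceil$. With high probability, at most $2\tau K$ entries are live after the iteration with $\sigma$ draws.
\end{subclaim}
\begin{proof}
At each vertex, call the $K$ best entries that are live before the iteration \emph{candidates}. They belong to distinct hubs. At every vertex with more than $K$ live entries, one of these hubs is drawn with high probability, and so only candidates can remain live.

Suppose there are more than $2\tau K$ candidates, and let $F$ consist of $2\tau K$ candidates of smallest value. Reveal the draws one at a time, and say that a vertex is \emph{reached} once a drawn hub has an entry of $F$ there. While fewer than $\tau$ vertices are reached, at least $\tau K$ entries of $F$ lie at unreached vertices. The next draw then reaches at least $\tau K/z$ new vertices in expectation, and never more than $4\tau$. Since $\sigma\tau K/z\ge C\tau\log n$, the adaptive Chernoff bound shows that $\tau$ vertices are reached with high probability. In that case the new threshold is at most the largest value in $F$, and no candidate outside $F$ passes.
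\end{proof}

The first iteration finds at most $4\tau$ live entries. By Subclaim~\ref{cl:live}, each later random iteration finds $O(\tau\log n)$ live entries in expectation, and also with high probability because one draw contributes at most $4\tau$. The final iteration follows one with $\sigma>z/2$, so it finds $O(\tau\log n)$ live entries as well. There are $O(z)$ explorations in total, and the work bound follows.
\end{proof}

\begin{lemma}\label{lem:round}
Suppose that $j=0$ or that tier $j$ satisfies (I1) and (I2). Let $v$ be a vertex with $d(o,v)<\theta^*$, and let $Q$ be a suffix of the shortest path from $o$ to $v$ that lies in $A$ and has at most $R^j$ edges. Assume that $d(c,v)<\rho(\beta)$ for every ball $\beta$ of tier $j$ whose root $c$ lies on $Q$ and ever becomes exact. If the first vertex of $Q$ is exact when a round begins, then $v$ is exact when it ends.
\end{lemma}

\begin{proof}
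Let $(c,x)$ be an edge of $Q$ with $c$ exact. Then the next edge step makes $x$ exact. Indeed, if $(c,x)$ were not among the $\tau$ edges used at $c$, then $\tau$ distinct vertices would be offered values at most $d(o,x)$, contradicting $d(o,x)<\theta^*$. This settles the case $j=0$.

For $j\ge1$, we show by induction on $g$ that after $g$ pairs of steps, either $v$ is exact or $Q$ has an exact vertex in $X_{j,g}$. This holds for $g=0$ because $X_{j,0}=U$. For the inductive step, let $c$ be the last exact vertex of $Q$ in $X_{j,g}$, and apply (I2) to its ball in $\B_{j,g}$ and the path $Q[c,v]$. If this path is in the tree, then Lemma~\ref{lem:ballstep} makes $v$ exact. Otherwise it has a vertex $x\in X_{j,g+1}$ such that the part before $x$ is in the tree. Either $x=c$, or the ball step makes the predecessor of $x$ exact and the edge step makes $x$ exact. This completes the induction, and the lemma follows from $X_{j,J}=\emptyset$.
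\end{proof}

Once the top tier is available, a single round carries out a phase. As in Dijkstra's algorithm, we keep \emph{tentative} labels in a search tree. The tentative label of $x\in U$ is the minimum of $d(s,u)+w(u,x)$ over settled $u$, and that of $s$ is initially $0$.

\begin{lemma}\label{lem:phase}
Suppose that tier $L$ satisfies (I1) and (I2). Run one round of a search with origin $s$, allowed set $U$, capacity $t+1$, and tier $L$, starting from the $t+1$ smallest tentative labels. Then each of the $t$ vertices of $U$ closest to $s$ is exact, and so these vertices hold the smallest labels.
\end{lemma}

\begin{proof}
Let $v$ be one of these vertices. At most $t$ vertices $x\in U$ satisfy $d(s,x)\le d(s,v)$, so $d(s,v)<\theta^*$. Distances increase along the shortest path to $v$, so its unsettled vertices form a suffix $Q$ with fewer than $t\le R^L$ edges. The tentative label of the first vertex of $Q$ is its distance and is among the $t$ smallest, so this vertex is exact at the start.

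Suppose that a ball $\beta$ of tier $L$ with root $c$ on $Q$ had $\rho(\beta)\le d(c,v)$. Being fresh, it has at least $\tau_L/2=2t$ unsettled witnesses $x$, each with $d(s,x)\le d(s,c)+\rho(\beta)\le d(s,v)$. This is impossible, so Lemma~\ref{lem:round} applies.
\end{proof}

\subsection{Maintaining the Balls}

For generation $g$, divide the phases into consecutive \emph{periods} of $2^{\max\{\lceil\log n\rceil-g,\,0\}}$ phases. Generation $0$ has a single period, and each period of generation $g$ is a union of at most two periods of generation $g+1$. Define caps by $p_0=0$ and
\[
p_i=4a_i\tau_i,\qquad\text{where}\quad a_i=1+2Jp_{i-1}/\tau_i .
\]
Since $\tau_{i-1}=4\tau_i$, we have $a_1=1$ and $a_i=1+32Ja_{i-1}$. Thus $a_i\le(\log n)^{O(L)}=n^{o(1)}$.

The following terms refer to a fixed pair $(i,g)$. The \emph{load} of a vertex is the number of balls built for $\B_{i,g}$ in the current period that have it as a witness, including balls that have since been discarded. A vertex is \emph{saturated} if its load is at least $p_i$. A ball of tier $i-1$ is \emph{heavy} if more than $\tau_i$ of its witnesses are saturated. A vertex becomes a \emph{portal} as soon as it is saturated or is the root of an existing heavy ball, and it remains a portal until the period ends. We let $X_{i,0}=U$, and we let $X_{i,g+1}$ be the set of unsettled portals of $(i,g)$.

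Each phase begins with an update. For $i=1,\ldots,L$, and for $g=0,\ldots,J-1$ within each tier, do the following.
\begin{enumerate}
\item[(S1)] If a period of generation $g$ begins, discard all of $\B_{i,g}$ and reset the loads and portals of $(i,g)$.
\item[(S2)] Discard the balls of $\B_{i,g}$ that have a settled root or are no longer fresh. Record the portals caused by the balls of tier $i-1$ built in this phase.
\item[(S3)] While some vertices of $X_{i,g}$ have no ball in $\B_{i,g}$, take a \emph{batch} of $t$ of them, or all if fewer remain. Build their balls in parallel, and then update the loads and portals.
\end{enumerate}
The phase then settles the next $t$ vertices by Lemma~\ref{lem:phase} and relaxes their out-edges.

It remains to say how the ball of a vertex $u$ is built in (S3). If $u$ is saturated, its ball has the tree $\{u\}$ and infinite radius. Otherwise, let $A$ be the set of unsettled, unsaturated vertices. Run $R$ rounds of a search with origin $u$, allowed set $A$, capacity $\tau_i$, and tier $i-1$, starting from the label $0$ at $u$. The tree consists of the labeled vertices whose parent pointers lead to $u$. The radius is
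\begin{equation}\label{eq:radius}
\rho=\min\Big\{\theta^*,\ \min_{c,\beta}\big(\text{label}(c)+\rho(\beta)\big)\Big\},
\end{equation}
where $c$ ranges over the vertices labeled at the end, and $\beta$ ranges over the balls of tier $i-1$ that are rooted at $c$ and are not heavy.

Suppose that $\rho$ is finite. If $\rho=\theta^*$, the witnesses are the $\tau_i$ labeled vertices. Otherwise the minimum is attained by a ball $\beta$ that is fresh and not heavy. It has at least $\tau_{i-1}/2-\tau_i=\tau_i$ witnesses in $A$, and we take $\tau_i$ of them. In both cases the new witnesses lie in $A$ and are within distance $\rho$ of $u$.

\begin{lemma}\label{lem:cover}
If $i=1$ or tier $i-1$ satisfies (I1) and (I2) when a ball of $\B_{i,g}$ is built, then this ball satisfies (I2) for as long as it exists.
\end{lemma}

\begin{proof}
During the life of the ball, $U$ only shrinks and portals remain portals. It therefore suffices to check (I2) when the ball is built. If its root $u$ is saturated, then $u\in X_{i,g+1}$ and we take $x=u$.

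Otherwise, let $P$ be a path as in (I2), and let $P_0$ be its longest prefix without a vertex of $X_{i,g+1}$. We must show that $P_0$ is in the tree, and for this it suffices that all its vertices become exact. The path $P_0$ lies in $A$, and each of its vertices $v$ has $d(u,v)<\rho\le\theta^*$. Let $c$ be an exact vertex of $P_0[u,v]$, and let $\beta$ be a ball of tier $i-1$ rooted at $c$. As $c$ is not a portal, $\beta$ is not heavy. Hence \eqref{eq:radius} gives
\[
d(u,c)+d(c,v)=d(u,v)<\rho\le d(u,c)+\rho(\beta).
\]
So Lemma~\ref{lem:round} applies to every subpath of $P_0$ with at most $R^{i-1}$ edges. By induction on $k$, all vertices within $kR^{i-1}$ edges of $u$ on $P_0$ are exact after $k$ rounds. Taking $k=R$ finishes the proof.
\end{proof}

\subsection{Counting the Balls}

\begin{lemma}\label{lem:count}
After each update, every tier satisfies (I1) and (I2). The total number of balls built is $n^{1+o(1)}$.
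\end{lemma}

\begin{proof}
We use induction on the tier $i$. Let $N_i$ be the total number of balls built in tier $i$, with $N_0=0$. New witnesses are unsaturated when their batch begins, so all loads in tier $i$ are at most $p_i+t\le2p_i$.

Fix one period of $(i,g)$ and define three quantities.
\begin{itemize}
\item $k$ is the number of vertices that belong to $X_{i,g}$ at some time in the period.
\item $D$ is the number of vertices settled in the phases of the period other than the last.
\item $E$ is the number of balls of tier $i-1$ built in the phases of the period other than the first.
\end{itemize}
A ball that is discarded for not being fresh has had more than $\tau_i/2$ of its witnesses settled. By the load bound, there are at most $D\cdot2p_i/(\tau_i/2)=16a_iD$ such balls. So at most $k+16a_iD$ balls are built in the period. Each has at most $\tau_i$ witnesses, so the number $S$ of vertices that become saturated satisfies
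\begin{equation}\label{eq:sat}
S\le(k+16a_iD)\frac{\tau_i}{p_i}=\frac{k}{4a_i}+4D.
\end{equation}

Now consider the balls of tier $i-1$ that exist when $(i,g)$ is first processed in the period. Each vertex is a witness of at most $2Jp_{i-1}$ of them, so at most $2Jp_{i-1}S/\tau_i=(a_i-1)S$ of them ever become heavy. At most $E$ other balls become heavy. The number of portals in the period is therefore at most
\begin{equation}\label{eq:portals}
a_iS+E\le k/4+4a_iD+E.
\end{equation}

For $g\ge\lceil\log n\rceil$, a period is a single phase and $D=E=0$. Then \eqref{eq:portals} gives $|X_{i,g+1}|\le|X_{i,g}|/4$, and hence $X_{i,J}=\emptyset$. The rest of (I1) holds by (S2) and (S3), since new balls are fresh. Invariant (I2) holds by Lemma~\ref{lem:cover}.

Let $k_g$ be the sum of $k$ over all periods of $(i,g)$. Over these periods, $D$ sums to at most $n$ and $E$ sums to at most $N_{i-1}$. A portal of one period of generation $g$ is counted in at most two periods of generation $g+1$. Thus
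\[
k_0=n,\qquad k_{g+1}\le k_g/2+8a_in+2N_{i-1},
\]
and so $k_g\le16a_in+4N_{i-1}$ for all $g$. It follows that $N_i\le J(32a_in+4N_{i-1})$, which gives $N_i\le n(\log n)^{O(L)}=n^{1+o(1)}$.
\end{proof}

\subsection{Completing the Algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:nonneg}]
Correctness follows from Lemmas~\ref{lem:phase} and~\ref{lem:count}. The parents of the settled vertices form the shortest path tree.

We next account for the bookkeeping. Say that a vertex \emph{changes status} when it is settled, when it becomes saturated for some $(i,g)$, or when its saturation is reset. Summing \eqref{eq:sat} over all periods shows that there are $n^{1+o(1)}$ status changes.

For each allowed set, namely $U$ and one set per pair $(i,g)$, every vertex keeps its out-edges into that set in a search tree ordered by weight. These trees support the edge steps, and a status change affects $\tilde O(\Delta)$ of their items. Each ball counts its unsettled witnesses and, for each generation of the next tier, its saturated witnesses. Each vertex lists the existing balls that have it as a witness. By the load bound there are $tn^{o(1)}$ of these, so a status change affects $tn^{o(1)}$ counters. A reset only touches data written during the period that ends. Together with the tentative labels, the bookkeeping takes $(m+nt)n^{o(1)}$ work, and polylogarithmic depth per batch and per phase.

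There are $n^{1+o(1)}$ searches. Each has capacity $tn^{o(1)}$ and at most $2RJ$ steps. By Lemma~\ref{lem:ballstep}, each takes $t\min\{\Delta,t\}\,n^{o(1)}$ work and $n^{o(1)}$ depth. Since $n\Delta=O(m)$, the total work is $\min\{mt,m+nt^2\}\,n^{o(1)}$.

In each phase, at most $LJ$ batches have fewer than $t$ vertices. So the number of batches is at most $\sum_iN_i/t+LJ\lceil n/t\rceil$, and the total depth is $n^{1+o(1)}/t$.
\end{proof}

\section{Negative Weights}\label{sec:negative}

This section proves Theorem~\ref{thm:reduction}; its notation is independent of Section~\ref{sec:nonneg}. Until the last proof, we assume that $G$ has no negative cycle, and our goal is a feasible potential. Fix $M>\sum_e|w(e)|$. We make $G$ strongly connected by adding the missing edges of a spanning cycle with weight $M$, and we add a loop of weight $0$ at every vertex. This creates no negative cycle.

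\subsection{Ladders}

\begin{definition}
A \emph{ladder} $\Lambda$ assigns to each vertex $v$ a nonempty finite set $\Lambda(v)\subset\R$ of \emph{levels}. Its \emph{width} is $\max_v|\Lambda(v)|$. The graph $G_\Lambda$ has a \emph{copy} $(v,p)$ of $v$ for each $p\in\Lambda(v)$. For each edge $(u,v)$ of $G$, including loops, and all $p\in\Lambda(u)$ and $q\in\Lambda(v)$, it has an edge from $(u,p)$ to $(v,q)$ of weight
\[
\max\{w(u,v),\,q-p\}.
\]
We write $D_\Lambda(u,v)$ for the least distance in $G_\Lambda$ from a copy of $u$ to a copy of $v$.
\end{definition}

We have $d(u,v)\le D_\Lambda(u,v)<\infty$ and $D_\Lambda(v,v)=0$. Whatever the levels are, they form a feasible potential of $G_\Lambda$. So, given starting values $f(u)$ on a set of vertices, one non-negative shortest path computation from an added source finds $\min_u\{f(u)+D_\Lambda(u,v)\}$ and a minimizer for every $v$. We call this a \emph{sweep}. A sweep in the reversed graph is defined in the same way.

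The ladder $\Lambda^{(3)}$ has the levels $\Lambda(v)\cup(\Lambda(v)-B)\cup(\Lambda(v)-2B)$, where $B$ is the difference between the largest and smallest levels of $\Lambda$. Its graph contains three translates of $G_\Lambda$. The loops provide zero-weight edges from every copy of $v$ in one translate to every copy of $v$ in the next. Therefore
\begin{equation}\label{eq:triple}
D_{\Lambda^{(3)}}(u,v)\le D_\Lambda(u,x)+D_\Lambda(x,x')+D_\Lambda(x',v)\qquad\text{for all }u,x,x',v.
\end{equation}

The recursion solves the following problem. Given a ladder $\Lambda$ and a set $N\subseteq V$, a \emph{solution} of $(\Lambda,N)$ is a function $y:N\to\R$ with
\[
y(r')\le y(r)+D_\Lambda(r,r')\qquad\text{for all }r,r'\in N.
\]
If every vertex has the levels $\{0,-M\}$, then $D_\Lambda(u,v)\le w(u,v)$ on every edge, and a solution of $(\Lambda,V)$ is a feasible potential of $G$.

\subsection{Betweenness Reduction}

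Let $b=2^{\lceil\sqrt{\log n}\rceil}$. In this subsection and the next, fix a ladder $\Lambda$ and a set $N$ with $|N|>b^3$, and write $D=D_\Lambda$. Let $N_0$ contain each vertex of $N$ independently with probability $1/b$, so that $N_0\neq\emptyset$ with high probability. Let $y$ be any solution of $(\Lambda^{(3)},N_0)$. Two sweeps compute
\[
\hi(v)=\min_{r\in N_0}\{y(r)+D(r,v)\},\qquad
\psi(\hat v)=\min_{(u,p)}\{\hi(u)+d_{G_\Lambda}((u,p),\hat v)\}
\]
for every vertex $v$ and every copy $\hat v$. Let $\lo(v)=\min_u\{\hi(u)+D(u,v)\}$, which is the least value of $\psi$ on a copy of $v$. The function $\psi$ is a feasible potential of $G_\Lambda$, and
\begin{equation}\label{eq:sandwich}
\lo(v)\le\psi(\hat v)\le\hi(v)\qquad\text{for every copy $\hat v$ of $v$}.
\end{equation}
For $r\in N_0$ and any $u$, inequality \eqref{eq:triple} and the choice of $y$ give $\lo(u)+D(u,r)\ge y(r)$. By the definition of $\hi$, we conclude that
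\begin{equation}\label{eq:fixed}
\lo(u)+D(u,r)+D(r,v)\ge\hi(v)\qquad\text{for all $r\in N_0$ and $u,v\in V$}.
\end{equation}

The next lemma is the subset betweenness reduction of~\cite{HLLZ}, with their proof adapted to our setting.

\begin{lemma}\label{lem:net}
Let $\ell=\lfloor|N|/b^3\rfloor$. With high probability, for every $S\subseteq V$ with $|S|\le\ell$, only $O(b\ell\log n)$ vertices $r\in N$ satisfy $\lo(u)+D(u,r)+D(r,v)<\hi(v)$ for some $u,v\in S$.
\end{lemma}

\begin{proof}
Fix $S$ and regard the values of $\lo$ and $\hi$ on $S$ as at most $2\ell$ free real variables. The set of vertices $r$ in question is determined by the signs of at most $\ell^2n$ affine functions of these variables, and these functions do not depend on $N_0$. Such functions have $n^{O(\ell)}$ sign patterns. Over all $S$, this gives a fixed family of $n^{O(\ell)}$ possible sets. A set with at least $Cb\ell\log n$ elements avoids $N_0$ with probability at most $n^{-C\ell}$, so with high probability every such set in the family meets $N_0$. By \eqref{eq:fixed}, the sets that actually occur avoid $N_0$.
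\end{proof}

For $r\in N$ and a number $\xi$, define
\[
\In(r,\xi)=\{x:\lo(x)+D(x,r)<\xi\},\qquad \Out(r,\xi)=\{x:\xi+D(r,x)<\hi(x)\}.
\]
The first set grows with $\xi$ and the second shrinks. We need to list these sets using sweeps alone. For that purpose we bound the overlap at \emph{every} vertex, and not only on average.

\begin{lemma}\label{lem:thresholds}
With high probability, $b^{O(1)}$ sweeps suffice to compute a set $Z\subseteq N$ of size $O(|N|\log^2n/b^2)$, numbers $\xi_r$ for $r\in N\setminus Z$, and the sets $\In(r,\xi_r)$ and $\Out(r,\xi_r)$, so that every vertex lies in $O(b^3\log n)$ of these sets.
\end{lemma}

\begin{proof}
We begin with a listing routine. Given numbers $\xi_r$ for some of the vertices $r$ and an integer $\kappa$, it finds for each $x$ either all $r$ with $x\in\Out(r,\xi_r)$ or $\kappa+1$ of them. Sample each $r$ with probability $1/(\kappa+1)$ and sweep from the sample with starting values $\xi_r$. If the result at $x$ is below $\hi(x)$, record the minimizer. Suppose that at most $\kappa$ vertices have been recorded for $x$ and some $r$ is missing. With probability $\Omega(1/\kappa)$, this $r$ is sampled and no recorded vertex is, in which case a new vertex is recorded. So $O(\kappa^2\log n)$ repetitions suffice. The sets $\In$ are listed in the same way, by reverse sweeps with starting values $-\xi_r$.

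Set $\kappa=\lceil Cb^3\log n\rceil$. We run $\nu=8\lceil\log n\rceil+1$ rounds of multiplicative weights, starting with weight $1$ on every vertex of $V$. In round $j$, let $\mu$ be the distribution proportional to the weights, and let $S$ consist of $\ell$ independent samples from $\mu$. Put
\[
\xi_r^j=\min_{u\in S}\{\lo(u)+D(u,r)\},
\]
and let $Z_j$ be the set of $r\in N$ for which $\Out(r,\xi_r^j)$ meets $S$. These take one sweep in each direction, and $|Z_j|=O(b\ell\log n)$ by Lemma~\ref{lem:net}.

For $r\notin Z_j$, both $\In(r,\xi^j_r)$ and $\Out(r,\xi^j_r)$ avoid $S$. Each belongs to a chain of at most $n+1$ sets that does not depend on $S$, so with high probability each has $\mu$-measure $O(\log n/\ell)$. Hence a vertex drawn from $\mu$ lies in $O(|N|\log n/\ell)\le\kappa/100$ of these sets in expectation. Call a vertex \emph{crowded} if it lies in more than $\kappa$ of them. The crowded vertices have measure at most $1/100$. We find them with the listing routine and double their weights.

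The final total weight is at most $n\cdot1.01^\nu$, so each vertex is crowded in at most $\log n+0.015\nu<\nu/4$ rounds. Let $Z=\bigcup_jZ_j$, and let $\xi_r$ be the median of $\xi_r^1,\ldots,\xi_r^\nu$. Suppose that $x$ lies in $\In(r,\xi_r)$ or $\Out(r,\xi_r)$ for some $r\notin Z$. By monotonicity, it lies in the corresponding set in at least $\nu/2$ rounds, and thus in at least $\nu/4$ rounds in which it is not crowded. These rounds account for at most $\nu\kappa$ memberships of $x$. So $x$ lies in at most $4\kappa$ of the final sets, and the listing routine with parameter $4\kappa$ finds them.
\end{proof}

\subsection{Shortcutting a Ladder}

\begin{lemma}\label{lem:double}
Given the output of Lemma~\ref{lem:thresholds}, we can compute a ladder $\Lambda'$ whose width exceeds the width $\lambda$ of $\Lambda$ by $O(b^3\log n)$, such that $D_{\Lambda'}\le D$ and
\[
D_{\Lambda'}(u,v)\le D(u,r)+D(r,v)\qquad\text{for all $u,v\in V$ and $r\in N\setminus Z$}.
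\]
This takes two non-negative shortest path computations on graphs with $\tilde O(b^3\lambda n)$ vertices and $\tilde O(b^3\lambda^2m)$ edges.
\end{lemma}

\begin{proof}
For $r\in N\setminus Z$, let $O_r=\Out(r,\xi_r)\cup\{r\}$ and $I_r=\In(r,\xi_r)\cup\{r\}$. Define two kinds of levels.
\begin{itemize}
\item For $x\in O_r$, let $q_r^+(x)$ be $\xi_r$ plus the least weight of a path in $G_\Lambda$ from a copy of $r$ to a copy of $x$ that uses only copies of vertices of $O_r$.
\item For $x\in I_r$, let $q_r^-(x)$ be $\xi_r$ minus the least weight of a path in $G_\Lambda$ from a copy of $x$ to a copy of $r$ that uses only copies of vertices of $I_r$.
\end{itemize}
Each kind is found by one computation on a disjoint union of induced subgraphs of $G_\Lambda$. Note that $q_r^+(r)=q_r^-(r)=\xi_r$. Let $\Lambda'(x)$ consist of the values of $\psi$ on the copies of $x$, together with all finite values $q_r^+(x)$ and $q_r^-(x)$. The size bounds follow from Lemma~\ref{lem:thresholds}.

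Map each copy $\hat x$ in $G_\Lambda$ to its \emph{image} $(x,\psi(\hat x))$ in $G_{\Lambda'}$. An edge $(\hat x,\hat z)$ of $G_\Lambda$ has weight at least $w(x,z)$, and at least $\psi(\hat z)-\psi(\hat x)$ because $\psi$ is feasible. So the image of an edge is no heavier than the edge itself, and $D_{\Lambda'}\le D$.

Now fix $r\in N\setminus Z$ and drop the subscript from $\xi_r$ and $q_r^\pm$.

\begin{subclaim}\label{cl:tight}
If $q^+(x)$ is finite, then $G_{\Lambda'}$ has a path from $(r,\xi)$ to $(x,q^+(x))$ of weight $q^+(x)-\xi$. If $q^-(x)$ is finite, then it has a path from $(x,q^-(x))$ to $(r,\xi)$ of weight $\xi-q^-(x)$.
\end{subclaim}
\begin{proof}
For each $x$ with finite $q^+(x)$, choose a path that attains $q^+(x)$ and has as few edges as possible. If $x\ne r$, the last edge of this path does not come from a loop, because such edges have non-negative weight. So it comes from an edge $(\pi(x),x)$ of $G$ with $\pi(x)\ne x$, and
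\[
q^+(\pi(x))+w(\pi(x),x)\le q^+(x).
\]
If equality holds, then the chosen path minus its last edge attains $q^+(\pi(x))$, so the path chosen for $\pi(x)$ has fewer edges than the one for $x$. Since $G$ has no negative cycle, equality would hold all the way around any cycle of $\pi$, which is impossible. Hence iterating $\pi$ leads to $r$. By the displayed inequality, the edge from $(\pi(x),q^+(\pi(x)))$ to $(x,q^+(x))$ has weight exactly $q^+(x)-q^+(\pi(x))$, and these weights telescope. The second statement is symmetric, using first edges.
\end{proof}

We show that $G_{\Lambda'}$ has a walk of weight at most $D(r,v)$ from $(r,\xi)$ to a copy of $v$. Let $P$ be a path in $G_\Lambda$ that attains $D(r,v)$. If $P$ uses only copies of vertices of $O_r$, this follows from Subclaim~\ref{cl:tight}. Otherwise, let $(\hat x,\hat z)$ be the first edge of $P$ with $z\notin O_r$, and let $\sigma$ be $\xi$ plus the weight of $P$ up to $\hat z$. Then
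\[
q^+(x)+w(x,z)\le\sigma\qquad\text{and}\qquad\psi(\hat z)\le\hi(z)\le\xi+D(r,z)\le\sigma,
\]
where the second chain uses \eqref{eq:sandwich} and $z\notin\Out(r,\xi)$. So the edge from $(x,q^+(x))$ to the image of $\hat z$ has weight at most $\sigma-q^+(x)$. By Subclaim~\ref{cl:tight}, we reach this image from $(r,\xi)$ with weight at most $\sigma-\xi$. From there we follow the image of the rest of $P$.

Similarly, there is a walk of weight at most $D(u,r)$ from a copy of $u$ to $(r,\xi)$. Let $P$ attain $D(u,r)$. If it uses only copies of vertices of $I_r$, we apply Subclaim~\ref{cl:tight}. Otherwise, let $(\hat z,\hat x)$ be its last edge with $z\notin I_r$, and let $\sigma$ be $\xi$ minus the weight of $P$ from $\hat z$ onward. Then
\[
\sigma+w(z,x)\le q^-(x)\qquad\text{and}\qquad\sigma\le\xi-D(z,r)\le\lo(z)\le\psi(\hat z).
\]
So the edge from the image of $\hat z$ to $(x,q^-(x))$ has weight at most $q^-(x)-\sigma$. We follow the image of $P$ up to $\hat z$, take this edge, and finish by Subclaim~\ref{cl:tight}. Joining the two walks at $(r,\xi)$ proves the lemma.
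\end{proof}

\subsection{Completing the Reduction}

We solve $(\Lambda,N)$ as follows. Let $H$ be the complete directed graph on $N$ with weights $D_\Lambda$. It has no negative cycle because $D_\Lambda\ge d$, and one sweep performs one round of Bellman-Ford on $H$. If $|N|\le b^3$, then $|N|$ rounds starting from $y=0$ give a solution. Otherwise, let $h=\lceil Cb\log n\rceil$, $k=\lceil\log h\rceil$, and $\Lambda_0=\Lambda$.
\begin{enumerate}
\item For $j=1,\ldots,k$, draw a fresh sample $N_0\subseteq N$ at rate $1/b$ and recursively solve $(\Lambda_{j-1}^{(3)},N_0)$. Apply Lemmas~\ref{lem:thresholds} and~\ref{lem:double} to $\Lambda_{j-1}$ and $N$ to obtain $\Lambda_j$.
\item Let $N'$ be the union of the $k$ sets $Z$ from step 1 and one more sample of $N$ at rate $1/b$. Recursively compute a solution $y'$ of $(\Lambda_k,N')$.
\item Run $h$ rounds of Bellman-Ford on $H$, starting from $y'$ on $N'$ and $\infty$ elsewhere, and return the result.
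\end{enumerate}

\begin{lemma}\label{lem:recursion}
If the recursive calls return solutions, then with high probability so does this procedure.
\end{lemma}

\begin{proof}
Consider a path in $H$ from $r$ to $r'$ with at most $2^j$ edges and no interior vertex in $N'$. Its weight is at least $D_{\Lambda_j}(r,r')$. This follows by induction on $j$, splitting the path at a middle vertex and applying Lemma~\ref{lem:double}. In particular, if $r,r'\in N'$ and the path has at most $h$ edges, then its weight is at least $y'(r')-y'(r)$.

Fix a simple shortest path in $H$ for each ordered pair of vertices. With high probability, the sample of step 2 meets the interior of each of their subpaths with $h$ edges. Define $y(v)=\min_{r\in N'}\{y'(r)+d_H(r,v)\}$, which is a solution by the triangle inequality. Take a minimizing $r$, and cut the fixed path from $r$ to $v$ at its vertices in $N'$. All pieces have at most $h$ edges. By the previous paragraph, the last vertex of $N'$ on the path is also a minimizer. So $y(v)$ is attained by a path with at most $h$ edges, and step 3 returns $y$.
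\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Suppose first that $G$ has no negative cycle. Run the procedure on $N=V$ with the levels $\{0,-M\}$. By Lemma~\ref{lem:recursion} it returns a feasible potential, and one more non-negative computation gives the shortest path tree.

With high probability, every recursive call has a set of size at most $3|N|/b$, since the sets $Z$ contribute $O(|N|\log^3n/b^2)$ vertices in total. The recursion therefore has depth $O(\sqrt{\log n})$. It has branching $O(\log n)$, and so it has $n^{o(1)}$ nodes. A node whose ladder has width $\lambda$ passes ladders of width at most $3(\lambda+O(b^3\log^2n))$ to its children, so all widths are $n^{o(1)}$. Each node makes $b^{O(1)}$ non-negative computations on graphs with $n^{1+o(1)}$ vertices and $mn^{o(1)}$ edges. Preparing such a graph and reading off the answer take near-linear work in its size and polylogarithmic depth.

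For an arbitrary input, stop the algorithm if it exceeds these bounds, and check whether its output is a feasible potential. With high probability this decides whether a negative cycle exists. If one does, order the edges and use binary search to find the shortest prefix that contains a negative cycle. Let $(u,v)$ be the last edge of this prefix. The earlier edges contain no negative cycle, so we can compute a shortest path from $v$ to $u$ among them. Together with $(u,v)$, it forms a negative cycle.
\end{proof}

\begin{thebibliography}{RHM$^+$23}

\bibitem[ABC$^+$24]{ABC}
V.~Ashvinkumar, A.~Bernstein, N.~Cao, C.~Grunau, B.~Haeupler, Y.~Jiang, D.~Nanongkai, and H.-H.~Su.
Parallel, distributed, and quantum exact single-source shortest paths with negative edge weights. In \emph{ESA}, 2024.

\bibitem[BGSS20]{BGSS}
G.~E.~Blelloch, Y.~Gu, J.~Shun, and Y.~Sun.
Parallelism in randomized incremental algorithms. \emph{Journal of the ACM}, 67(5), 2020.

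\bibitem[BTZ98]{BTZ}
G.~S.~Brodal, J.~L.~Tr\"aff, and C.~D.~Zaroliagis.
A parallel priority queue with constant time operations. \emph{Journal of Parallel and Distributed Computing}, 49(1), 1998.

\bibitem[CF23]{CF23}
N.~Cao and J.~T.~Fineman.
Parallel exact shortest paths in almost linear work and square root depth. In \emph{SODA}, 2023.

\bibitem[Coh97]{Coh97}
E.~Cohen.
Size-estimation framework with applications to transitive closure and reachability. \emph{Journal of Computer and System Sciences}, 55(3), 1997.

\bibitem[Fin24]{Fin24}
J.~T.~Fineman.
Single-source shortest paths with negative real weights in $\tilde O(mn^{8/9})$ time. In \emph{STOC}, 2024.

\bibitem[HLLZ26]{HLLZ}
I.~M.~Hair, G.~Z.~Li, J.~Li, and J.~Zhang.
Bellman-Ford in almost-linear time. arXiv:2607.19346, 2026.

\bibitem[KNS26]{KNS}
A.~Karczmarz, W.~Nadara, and M.~Soko\l{}owski.
Strongly polynomial parallel work-depth tradeoffs for directed SSSP. In \emph{SODA}, 2026.

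\bibitem[KS21]{KS21}
A.~Karczmarz and P.~Sankowski.
A deterministic parallel APSP algorithm and its applications. In \emph{SODA}, 2021.

\bibitem[KS26]{KS26}
S.~Khanna and J.~Song.
An $n^{2+o(1)}$ time algorithm for single-source negative weight shortest paths. arXiv:2602.16638, 2026.

\bibitem[LLRZ26]{LLRZ}
G.~Z.~Li, J.~Li, S.~Rao, and J.~Zhang.
Shortcutting for negative-weight shortest path. In \emph{STOC}, 2026.

\bibitem[LLZ26]{LLZ}
G.~Z.~Li, J.~Li, and J.~Zhang.
Bellman-Ford in almost-linear time for dense graphs. arXiv:2602.16153, 2026.

\bibitem[MVV87]{MVV}
K.~Mulmuley, U.~V.~Vazirani, and V.~V.~Vazirani.
Matching is as easy as matrix inversion. \emph{Combinatorica}, 7(1), 1987.

\bibitem[PW20]{PW20}
M.~Probst Gutenberg and C.~Wulff-Nilsen.
Fully-dynamic all-pairs shortest paths: Improved worst-case time and space bounds. In \emph{SODA}, 2020.

\bibitem[RHM$^+$23]{RHMGZ}
V.~Rozho\v{n}, B.~Haeupler, A.~Martinsson, C.~Grunau, and G.~Zuzic.
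Parallel breadth-first search and exact shortest paths and stronger notions for approximate distances. In \emph{STOC}, 2023.

\bibitem[Spe97]{Spe97}
T.~H.~Spencer.
Time-work tradeoffs for parallel algorithms. \emph{Journal of the ACM}, 44(5), 1997.

\end{thebibliography}

\end{document}
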